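# The Steenrod algebra in the homology of $\mathrm{GL}_n(\mathbb F_2)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an $\mathbb E_\infty$-map from the mod 2 chains on the groups $\mathrm{GL}_n(\mathbb F_2)$ to the cobar construction of the dual Steenrod algebra $A_*$, and prove that it exhibits all of $A_*$ as a quotient of the stability Hopf algebra. The same holds for $\mathrm{GL}_n(\mathbb Z)$. Hence these groups need infinitely many higher-order stabilisation maps, including maps of slopes $\frac23,\frac56,\frac67,\frac{13}{14},\dots$. The construction rests on a new description of the Adams $E_2$-page of the sphere: it is dual to the coherent cohomology of a line bundle on partial compactifications of the stacks $B\mathrm{GL}_n(\mathbb F_2)$.

## 1. Introduction

Quillen computed the homology of $\mathrm{GL}_n(\mathbb F_2)$ at odd primes, and proved that its reduced mod 2 homology vanishes as $n\to\infty$ [Qui72]. The unstable mod 2 homology remains largely unknown. Lahtinen and Sprehn found non-zero classes in degrees linear in $n$ [LS18], and Galatius, Kupers and Randal-Williams proved a vanishing line of slope $\frac23$ [GKRW18b].

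These homology groups are the homotopy groups of a graded $\mathbb E_\infty$-algebra $\mathrm{CGL}(\mathbb F_2)$. Randal-Williams attached to such an algebra $R$ a *stability Hopf algebra* $\Delta_R$, which governs all its stability and periodicity phenomena of slope below 1 [RW25]. Wang computed $\Delta_{\mathrm{CGL}(\mathbb F_2)}$ through grading 5 and mapped it onto the eight-dimensional quotient $A(1)_*$ of the dual Steenrod algebra. This proved that the slope $\frac23$ is optimal [Wan26]. It is suggested in [Wan26, §6.2] that the occurrence of $A(1)$ is accidental. We show that the whole Steenrod algebra $A$ occurs.

**Theorem 1.1** (§4, §6). *Let $\mathcal O$ be $\mathbb F_2$, $\mathbb Z$, or any Dedekind domain with quotient $\mathbb F_2$. There is an $\mathbb E_\infty$-map $\Psi:\mathrm{CGL}(\mathcal O)\to\mathrm{Cobar}(A_*)$, giving multiplicative maps*
$$H_d(\mathrm{GL}_n(\mathcal O);\mathbb F_2)\longrightarrow \mathrm{Ext}_A^{n-d,\,n}(\mathbb F_2,\mathbb F_2),$$
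*and the induced map of Hopf algebras $\Delta_{\mathrm{CGL}(\mathcal O)}\to A_*$ is surjective.*

In particular the stability Hopf algebra is not finitely generated.

The explanation is geometric. Let $M_n$ be the stack over $\mathbb F_2$ of rank $n$ vector bundles $V$ with a linear map $\varphi:V^{(1)}\to V$ from the Frobenius twist, and put $L=\det V^*$. The locus where $\varphi$ is invertible is $B\mathrm{GL}_n(\mathbb F_2)$. The duals of the complexes $R\Gamma(M_n;L)$ form a graded $\mathbb E_\infty$-algebra $\mathrm{CM}$, and $\Psi$ is dual to restriction to this open locus.

**Theorem 1.2** (§3). *There is an equivalence of $\mathbb E_\infty$-algebras $\mathrm{CM}\simeq\mathrm{Cobar}(A_*)$. In particular, for all $s$ and $n$,*
$$\mathrm{Ext}^{s,n}_A(\mathbb F_2,\mathbb F_2)^\vee\cong H^{n-s}(M_n;L)\cong H^{n-s}\big(\mathrm{GL}_n;\ \det V^*\otimes S^n(V^{(1)}\otimes V^*)\big),$$
*where the last term is the cohomology of the algebraic group.*

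Thus each internal degree of the Adams $E_2$-page is computed by one finite-dimensional representation.

In [RW25] a higher-order stability theorem is a vanishing line for a *Smith–Toda complex* $R/(\alpha_1,\dots,\alpha_r)$. This is an iterated cofibre, where $\alpha_i$ is a self-map of $R/(\alpha_1,\dots,\alpha_{i-1})$. A self-map raising rank by $a$ and degree by $b$ has *slope* $b/a$.

**Theorem 1.3** (§5). *Let $\mathcal O$ be as above, and let $N=2^s(2^t-1)$ with $0\le s<t$. If $\mathrm{CGL}(\mathcal O)/(\alpha_1,\dots,\alpha_r)$ has a vanishing line of slope greater than $1-\frac1N$, then some $\alpha_i$ is non-nilpotent of slope exactly $1-\frac1N$. In particular no Smith–Toda complex has a vanishing line of slope 1.*

For $\mathbb F_2$ and $\mathbb Z$, Smith–Toda complexes with vanishing lines of any slope below 1 exist [RW25, Theorem A]. So periodicities of all the slopes
$$0,\ \tfrac23,\ \tfrac56,\ \tfrac67,\ \tfrac{13}{14},\ \tfrac{14}{15},\ \tfrac{27}{28},\ \dots$$
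do occur. The first is ordinary stabilisation, and the second is Wang's periodicity.

We do not determine $\Delta_{\mathrm{CGL}(\mathbb F_2)}$ completely: by Wang's calculation it is larger than $A_*$ in grading 4 (see Remark 4.4). We also do not know whether $\Psi$ is surjective on homotopy groups.

### 1.1. Outline

§2 fixes conventions and defines $\mathrm{CM}$. In §3 we twist $L$ by polynomial functors of $V$ to produce $\mathrm{CM}$-modules with explicit cells. One of them approximates the trivial module, which gives the size of $\Delta_{\mathrm{CM}}$. Another gives Milnor's coproduct. In §4 we compare $M_n$ with its open locus, raising the order of pole one step at a time. §5 proves the statement about slopes, and §6 passes from $\mathbb F_2$ to other rings. No machine computation is used.

## 2. Backgrounds

### 2.1. Conventions

Put $k=\mathbb F_2$ and $\mathrm{CGL}=\mathrm{CGL}(\mathbb F_2)$. The symbol $\mathrm{GL}_n$ alone denotes the algebraic group over $k$. As in [Wan26, §4], we work with complexes of $k$-modules graded by *rank*. We write $\pi_{n,d}$ for homology in rank $n$ and degree $d$, and $\Sigma^{a,b}$ for the shift.

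The *cells* of a module $N$ over a connected $\mathbb E_\infty$-algebra $R$ are the groups $\pi_{*,*}(k\otimes_RN)$. They form a comodule over the Hopf algebra $\pi_{*,*}(k\otimes_Rk)$, compatibly with tensor products and long exact sequences.

The algebra $R$ satisfies (SCE) if $\pi_{n,d}(k\otimes_Rk)=0$ for $d<n$. In that case $\Delta_R=\bigoplus_n\pi_{n,n}(k\otimes_Rk)$, and there is a natural $\mathbb E_\infty$-map $R\to\mathrm{Cobar}(\Delta_R)$. It is an equivalence if $k\otimes_Rk$ is concentrated on the line $d=n$ [RW25, Proposition 2.2]. For a Dedekind domain $\mathcal O$, the algebra $\mathrm{CGL}(\mathcal O)$ satisfies (SCE) by [Cha80].

Let $V$ be free of rank $n$ over $\mathbb F_2$ or $\mathbb Z$, and let $W$ be a summand of rank $w>0$. We use four posets.

- $\mathcal T(V)$ consists of the non-zero proper summands of $V$.
- $\mathcal T(V,W)$ consists of the non-zero $U$ such that $U\oplus W$ is a summand of $V$.
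- $\mathcal S(V)$ consists of the splittings $V=V_0\oplus V_1$ into non-zero summands, ordered by inclusion of $V_0$ and reverse inclusion of $V_1$.
- $\mathcal S(V,W)\subset\mathcal S(V)$ consists of the splittings with $W\subset V_1$.

**Theorem 2.1** (Solomon–Tits, Charney [Cha80]; see [GKRW18b, §§3–4], [KMP22, §4]). *The posets $\mathcal T(V)$ and $\mathcal S(V)$ are $(n-2)$-spherical. The posets $\mathcal T(V,W)$ and $\mathcal S(V,W)$ are $(n-w-1)$-spherical.*

### 2.2. Strict polynomial functors

Let $\mathcal P_m$ be the category of strict polynomial functors of degree $m$ over $k$. Write $B^{(e)}$ for the $e$-th Frobenius twist of $B$, and $S^\mu=\bigotimes_iS^{\mu_i}$. We need the following standard facts.

- **(P1)** For $n\ge m$, evaluation on $k^n$ identifies $\mathrm{Ext}_{\mathcal P_m}$ with $\mathrm{Ext}_{\mathrm{GL}_n}$ [FS97, 3.13].
- **(P2)** Every object of $\mathcal P_m$ has a finite injective resolution by summands of sums of the $S^\mu$ [FS97], [AB88].
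- **(P3)** $\mathrm{Ext}^*(\Lambda^{2^ec},\Lambda^{c(e)})$ is $k$, in degree $(2^e-1)c$. Also $\mathrm{Ext}^*(\Lambda^{2^ec},S^{c(e)})=0$ for $c\geq2$ [FFSS99, §§4–5].
- **(P4)** $\mathrm{Ext}^*(B,B'\otimes B'')\cong\mathrm{Ext}^*\big(B(U_1\oplus U_2),B'(U_1)\otimes B''(U_2)\big)$, where the right side is taken in bifunctors [FFSS99, §1].
- **(P5)** $S^i(X^*\otimes Y)$ has a natural filtration with quotients $\mathrm{Hom}(B(X),B'(Y))$, where $B,B'\in\mathcal P_i$ [ABW82].

### 2.3. Frobenius modules

Call a pair $(V,\varphi)$ as in the introduction a *Frobenius module*. We have $M_n=[\mathrm{Hom}(V^{(1)},V)/\mathrm{GL}_n]$. If $E$ is a finite-dimensional representation on which the centre acts with weight $-a$, then
$$R\Gamma(M_n;E)=R\Gamma\big(\mathrm{GL}_n;E\otimes S^a(V^{(1)}\otimes V^*)\big).\tag{2.2}$$
This has finite-dimensional cohomology, and it vanishes if $a<0$.

Direct sum makes $\bigsqcup_nM_n$ a commutative monoid in stacks. The line bundle $L$ is multiplicative, with no signs in characteristic 2. By the Künneth formula, $\mathrm{CM}(n)=R\Gamma(M_n;L)^\vee$ defines a connected graded $\mathbb E_\infty$-algebra.

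The determinant $\det\varphi$ is a multiplicative section of $L$. By Lang's theorem its non-vanishing locus is $B\mathrm{GL}_n(\mathbb F_2)$, and it trivialises $L$ there. Restriction therefore gives an $\mathbb E_\infty$-map
$$\Psi:\mathrm{CGL}\to\mathrm{CM}.$$

## 3. The detector

This section proves Theorem 1.2.

A *coefficient complex* is a bounded complex $E$ whose terms are strict polynomial functors of $V$, and whose differentials are natural in the Frobenius module $(V,\varphi)$. Put
$$\mathrm{CM}(E)(n)=R\Gamma(M_n;L\otimes E)^\vee.$$
The two projections from $V_1\oplus V_2$ give maps $(E\otimes E')(V_1\oplus V_2)\to E(V_1)\otimes E'(V_2)$. These are associative and symmetric, so $\mathrm{CM}(-)$ is a contravariant lax symmetric monoidal functor. In particular $\mathrm{CM}(E)$ is a $\mathrm{CM}$-module, and there are products
$$\mathrm{CM}(E)\otimes_{\mathrm{CM}}\mathrm{CM}(E')\to\mathrm{CM}(E\otimes E').$$
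If $B\in\mathcal P_m$, then by (2.2) and (P1) the module $\mathrm{CM}(B)$ vanishes in ranks below $m$. In rank $m$ it is $R\mathrm{Hom}(\Lambda^m,B)^\vee$.

### 3.1. Free modules

Let $C=[V^{(1)}\xrightarrow{\varphi}V]$, with $V$ in degree 0. Let $K^a$ be the Koszul complex of $\varphi$, which has $\Lambda^jV^{(1)}\otimes S^{a-j}V$ in homological degree $j$. Thus $K^1=C$. The next proof uses Kempf's method of pushing forward Koszul complexes [Wey03, Chapter 5].

**Lemma 3.1.** *Let $E$ be a coefficient complex. Then $\mathrm{CM}(K^a\otimes E)=0$ for $a\ge2$. Moreover $\mathrm{CM}(C)(1)=k$, and multiplication by its generator is an equivalence $\Sigma^{1,0}\mathrm{CM}(E)\to\mathrm{CM}(C\otimes E)$.*

*Proof.* Everything vanishes in rank 0, so let $n,a\ge1$. Let $P\subset\mathrm{GL}_n$ be the stabiliser of a hyperplane $V'$, and put $Q=V/V'$. The derived induction of $Q^b$ from $P$ to $\mathrm{GL}_n$ is $S^bV$ for $b\geq0$, and is zero for $-n<b<0$.

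Consider the Koszul complex of the composite $V^{(1)}\to V\to Q$, twisted by $Q^a$. Its terms are
$$\Lambda^jV^{(1)}\otimes Q^{a-j}\otimes S(V^{(1)}\otimes V^*),\qquad 0\le j\le n,$$
and it resolves $Q^a\otimes S(V^{(1)}\otimes V'^*)$. Since $a-j>-n$, its derived induction is $K^a$. Hence
$$R\Gamma(M_n;L\otimes K^a\otimes E)\simeq R\Gamma\big(P;\ \det V'^*\otimes Q^{a-1}\otimes E\otimes S(V^{(1)}\otimes V'^*)\big).$$

Now consider weights for $\mathrm{GL}(Q)$. They are non-negative on $E$ and on $S(V^{(1)}\otimes V'^*)$. They are positive on the augmentation ideal of the coordinate ring $S(Q\otimes V'^*)$ of the unipotent radical. Only weight zero contributes to the cohomology of $P$, so the right side vanishes for $a\ge2$.

For $a=1$ the weight zero part gives
$$R\Gamma\big(\mathrm{GL}(V');\det V'^*\otimes E(V')\otimes S(V'^{(1)}\otimes V'^*)\big)=R\Gamma(M_{n-1};L\otimes E).$$
Taking $n=1$ and $E=k$ shows that $\mathrm{CM}(C)(1)=k$. In general the equivalence is obtained by restricting to direct sums $Q\oplus V'$ with $\varphi|_Q=0$, and projecting $C\otimes E$ to $Q\otimes E(V')$. This is the dual of the stated multiplication. ∎

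For $B\in\mathcal P_m$, let $B(C)$ be the normalised complex obtained by applying $B$ to the simplicial bundle corresponding to $C$ under Dold–Kan. It is a coefficient complex and is exact in $B$. We have $(B\otimes B')(C)\simeq B(C)\otimes B'(C)$ by Eilenberg–Zilber, and $S^a(C)\simeq K^a$ naturally [Köc01, §2].

The degree 0 term of $B(C)$ is $B(V)$, and the other terms have polynomial degree greater than $m$. So $\mathrm{CM}(B(C))(m)=R\mathrm{Hom}(\Lambda^m,B)^\vee$.

**Lemma 3.2.** *For $B\in\mathcal P_m$ and any coefficient complex $E$, multiplication is an equivalence*
$$R\mathrm{Hom}(\Lambda^m,B)^\vee\otimes\Sigma^{m,0}\mathrm{CM}(E)\longrightarrow\mathrm{CM}(B(C)\otimes E).$$

*Proof.* Both sides take short exact sequences in $B$ to cofibre sequences. By (P2) we may assume $B=S^\mu$, so that $B(C)\simeq\bigotimes_iK^{\mu_i}$. If some $\mu_i\geq2$, both sides vanish by Lemma 3.1. Otherwise $B(C)\simeq C^{\otimes m}$, and we apply that lemma $m$ times. ∎

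### 3.2. Cells of exterior and symmetric powers

**Proposition 3.3.** *Let $X$ be $\Lambda$ or $S$, and let $c,e\geq0$.*

1. *The cells of $\mathrm{CM}(X^{c(e)})$ have a basis indexed by the sequences $(j_e,j_{e+1},\dots)$ of non-negative integers with sum $c$, subject to $j_i\le1$ if $X=S$. Such a sequence has bidegree $(n,n-c)$, where $n=\sum_i2^ij_i$.*
2. *For every coefficient complex $E$, the product $\mathrm{CM}(X^{c(e)})\otimes_{\mathrm{CM}}\mathrm{CM}(E)\to\mathrm{CM}(X^{c(e)}\otimes E)$ is an equivalence.*

*Proof.* The case $c=0$ is trivial, so let $c>0$. The mapping cylinder of $\varphi$ is naturally homotopy equivalent to $V$, and contains $V^{(1)}$ with quotient $C$. Apply $X^{c(e)}$ to the corresponding simplicial bundle, and filter by the number of factors from $V^{(1)}$. This gives a model for $X^{c(e)}(V)$ with filtration quotients
$$X^{j(e)}(C)\otimes X^{(c-j)(e+1)}(V),\qquad0\le j\le c.$$
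By Lemma 3.2 and (P3), $\mathrm{CM}(X^{c(e)})$ has a finite filtration with quotients
$$\Sigma^{2^ej,\,(2^e-1)j}\,\mathrm{CM}(X^{(c-j)(e+1)}),$$
where only $j\le1$ occurs if $X=S$.

Iterate this. For $c'>0$ the module $\mathrm{CM}(X^{c'(e')})$ vanishes in ranks below $2^{e'}$, so the process stops in each rank. The resulting cells are those listed in (1). They all lie on the line $d=n-c$, so none can cancel.

For (2), use the same filtration and induct on $c$. Lemma 3.2 identifies the product on the $j$-th quotient with a shift of the product for $X^{(c-j)(e+1)}$, or with a map between zero modules. It is thus an equivalence for $j>0$. So the cofibre of the product for $X^{c(e)}$ is independent of $e$. It vanishes in ranks below $2^e$, and is therefore zero. ∎

### 3.3. The trivial module

**Lemma 3.4.** *If $B\in\mathcal P_i$ with $i>0$, and $n\ge2i$, then $R\Gamma(M_n;B(V^*))=0$.*

*Proof.* Put $U=V^*$. By (2.2), the complex in question is
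$$R\Gamma\big(\mathrm{GL}(U);S^i(U^{(1)*}\otimes U)\otimes B(U)\big).$$
By (P5), the coefficients have a filtration with quotients $\mathrm{Hom}(B'^{(1)},B''\otimes B)$, where source and target lie in $\mathcal P_{2i}$. By (P1), the cohomology is independent of $n\ge2i$.

So take $U=U_1\oplus U_2$ with $\dim U_1=\dim U_2=2i$. Restriction and projection give a map to
$$R\Gamma\big(\mathrm{GL}(U_1)\times\mathrm{GL}(U_2);S^i(U^{(1)*}\otimes U_1)\otimes B(U_2)\big).$$
By (P4) this map is an equivalence on each filtration quotient, hence an equivalence. The new coefficients are
$$\bigoplus_{a+b=i}S^a(U_1^{(1)*}\otimes U_1)\otimes S^b(U_2^{(1)*}\otimes U_1)\otimes B(U_2).$$
The centre of $\mathrm{GL}(U_1)$ acts with weight $b-a$, so only $a=b=i/2$ can contribute. This settles odd $i$. For even $i$, the $\mathrm{GL}(U_1)$-cohomology of that summand vanishes by induction, applied to the functor $S^{i/2}(U_2^{(1)*}\otimes-)$. ∎

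**Corollary 3.5.** *The complex $k\otimes_{\mathrm{CM}}k$ is concentrated on the line $d=n$, and $\Delta_{\mathrm{CM}}$ has the same dimension as $A_*$ in each grading. In ranks at most $2m$, the cells of $\mathrm{CM}(\Lambda^m)$ form the comodule $\Sigma^{m,0}\Delta_{\mathrm{CM}}$.*

*Proof.* In rank $m+i$ we have $L\otimes\Lambda^mV=\Lambda^iV^*$. So $\mathrm{CM}(\Lambda^m)$ is $k$ in rank $m$, and vanishes in ranks $m+1,\dots,2m$ by Lemma 3.4. Projection to the bottom rank is therefore a module map $\mathrm{CM}(\Lambda^m)\to\Sigma^{m,0}k$ which is an equivalence in ranks at most $2m$. This gives the last statement.

Now fix $i$ and take $m\geq i$. By Proposition 3.3, $(k\otimes_{\mathrm{CM}}k)(i)$ is concentrated in degree $i$. It has a basis indexed by the sequences $(j_1,j_2,\dots)$ with $\sum_e(2^e-1)j_e=i$. These also index the monomials of degree $i$ in $A_*=k[\xi_1,\xi_2,\dots]$. ∎

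### 3.4. Proof of Theorem 1.2

Write $\Delta=\Delta_{\mathrm{CM}}$, and let $H$ be its graded dual. By Corollary 3.5 we have $\mathrm{CM}\simeq\mathrm{Cobar}(\Delta)$. It remains to identify $\Delta$.

For $B\in\mathcal P_m$ define $H$-modules
$$T^j(B)=\bigoplus_n\pi_{n,\,n-m+j}\big(k\otimes_{\mathrm{CM}}\mathrm{CM}(B)\big)^\vee.$$
These form a cohomological functor of $B$. By Proposition 3.3, $T^j(S^\mu)=0$ for $j\ne0$. By (P2), it follows that $T^j=0$ for $j<0$, so $T^0$ is left exact.

Put $\mathbb V=T^0(V)$. It has a basis $x_0,x_1,\dots$, with $x_i$ in rank $2^i$. By Proposition 3.3(2), $T^0(V^{\otimes m})=\mathbb V^{\otimes m}$, compatibly with permutations. The module $\mathbb V$ will play the part of the span of the classes $x^{2^i}\in H^*(\mathbb{RP}^\infty)$ in Milnor's calculation [Mil58].

**Claim.** *Let $c_{j,i}\in\Delta(2^j-2^i)$ be the matrix coefficient of $\mathbb V$ from $x_i$ to $x_j$. Then $c_{j+1,i+1}=c_{j,i}^2$.*

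*Proof of claim.* We use the exact sequences
$$0\to\Lambda^2\to V^{\otimes2}\to S^2\to0,\qquad 0\to V^{(1)}\to S^2\to\Lambda^2\to0.$$
By Proposition 3.3, $T^1(\Lambda^2)=T^1(S^2)=0$. Let $\tau$ be the transposition of tensor factors. It fixes $\Lambda^2$, so $T^0(\Lambda^2)$ embeds in $(\mathbb V^{\otimes2})^\tau$. By the count in Proposition 3.3(1), the two are equal.

The map $\mathbb V^{\otimes2}\to T^0(S^2)$ is onto, and the composite $V^{\otimes2}\to S^2\to\Lambda^2\to V^{\otimes2}$ is $1+\tau$. So the second sequence gives
$$T^1(V^{(1)})\cong(\mathbb V^{\otimes2})^\tau/(1+\tau)\mathbb V^{\otimes2}.$$
This module has basis $x_i\otimes x_i$ and matrix coefficients $c_{j,i}^2$.

Finally, $\varphi:V^{(1)}\to V$ is a map of coefficient complexes, so it induces an $H$-linear map $T^1(V^{(1)})\to\mathbb V$. By Lemma 3.1 the module $\mathrm{CM}(C)$ has a single cell, in rank 1. Hence this map is bijective in ranks above 1, and sends $x_i\otimes x_i$ to $x_{i+1}$. ◂

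Put $\xi_e=c_{e,0}$. The claim gives $c_{i+e,i}=\xi_e^{2^i}$, and the coproduct formula for matrix coefficients becomes
$$\psi(\xi_n)=\sum_ic_{n,i}\otimes c_{i,0}=\sum_i\xi_{n-i}^{2^i}\otimes\xi_i.$$
We have thus defined a map of Hopf algebras $A_*\to\Delta$.

Suppose a homogeneous $h\in H$ vanishes on its image. That image contains all matrix coefficients of $\mathbb V^{\otimes m}$, so $h$ acts as zero on $\mathbb V^{\otimes m}$. By left exactness, $T^0(\Lambda^m)$ is a submodule of $\mathbb V^{\otimes m}$. By Corollary 3.5, this submodule agrees in ranks at most $2m$ with the free $H$-module on a class of rank $m$. Taking $m\geq|h|$ gives $h=0$.

So $A_*\to\Delta$ is surjective, and it is bijective by the dimension count. The formula for Ext follows from $\pi_{n,d}\mathrm{Cobar}(A_*)=\mathrm{Ext}_A^{n-d,n}(k,k)$ and (2.2). ∎

## 4. The map $\mathrm{CGL}\to\mathrm{CM}$

The goal of this section is the following result.

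**Theorem 4.1.** *We have $\pi_{n,d}(k\otimes_{\mathrm{CGL}}\mathrm{CM})=0$ for $d<n$.*

*Proof of Theorem 1.1 for $\mathbb F_2$, assuming Theorem 4.1.* The $\mathrm{CM}$-module $Y=k\otimes_{\mathrm{CGL}}\mathrm{CM}$ is $k$ in rank 0. Let $Y_+$ be its part of positive rank. Applying $-\otimes_{\mathrm{CM}}k$ gives a cofibre sequence
$$Y_+\otimes_{\mathrm{CM}}k\to k\otimes_{\mathrm{CGL}}k\to k\otimes_{\mathrm{CM}}k.$$
Filtering $Y_+$ by rank, the first term is built from the objects $Y(a)\otimes(k\otimes_{\mathrm{CM}}k)$, with $Y(a)$ placed in rank $a$. These vanish for $d<n$, by Theorem 4.1 and Corollary 3.5. So the second map is onto on $\pi_{n,n}$. ∎

### 4.1. Polynomial coefficients for the finite groups

A functor $\Phi$ from finite-dimensional $\mathbb F_2$-vector spaces to $k$-modules gives a $\mathrm{CGL}$-module $\mathrm{CGL}_\Phi$, with $\mathrm{CGL}_\Phi(t)=C_*(\mathrm{GL}_t(\mathbb F_2);\Phi(k^t))$. In this section the degree of a functor is meant in the sense of Eilenberg and Mac Lane.

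**Lemma 4.2.** *If $\Phi$ has degree at most $i$, then $\pi_{t,d}(k\otimes_{\mathrm{CGL}}\mathrm{CGL}_\Phi)=0$ for $d<t-i$.*

*Proof.* Fix $t$. Let $\mathcal B(\Phi)$ be the complex whose degree $p$ term is $\bigoplus\Phi(W)$, summed over decompositions $k^t=V_1\oplus\dots\oplus V_p\oplus W$ with all $V_j\neq0$. Its differential merges adjacent summands. By Shapiro's lemma, the bar construction $(k\otimes_{\mathrm{CGL}}\mathrm{CGL}_\Phi)(t)$ is the complex of homotopy orbits of $\mathrm{GL}_t(\mathbb F_2)$ on $\mathcal B(\Phi)$. It suffices to show $H_j\mathcal B(\Phi)=0$ for $j+i<t$. Note that $\mathcal B$ is exact in $\Phi$.

First consider the non-polynomial functor $k[\mathrm{Hom}(k^s,-)]$. Its complex splits over the maps $f:k^s\to k^t$. For $f\ne0$ the summand is the augmented chain complex of $\mathcal S(k^t,\operatorname{im}f)$, shifted up by one. By Theorem 2.1 its homology lies in degree $t-\operatorname{rk}f$. For $f=0$ the summand is acyclic unless $t=0$.

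Put $J(W)=k[W]/k[0]$. Then $J^{\otimes s}$ is a summand of $k[\mathrm{Hom}(k^s,-)]$, so $\mathcal B(J^{\otimes s})$ has no homology below degree $t-s$. Let $Z(W)$ be the reduced normalised bar complex of the group $W$, which is $J(W)^{\otimes s}$ in each degree $s\ge1$. It follows that the total complex $\mathcal B(Z^{\otimes i})$ has no homology below degree $t$.

Since $H_s(W;k)$ is the divided power $\Gamma^sW$, the functor $H_s(Z^{\otimes i})$ has degree at most $s$. It vanishes for $s<i$, and is the tensor power functor $\otimes^i$ for $s=i$.

Suppose the assertion fails. Choose $j$, $i$ and $\Phi$ of degree at most $i$ with $H_j\mathcal B(\Phi)\ne0$ and with $j+i<t$ minimal. The $i$-th cross-effect of $\Phi$ is multi-additive, so it gives a map to $\Phi$ from a sum of copies of $\otimes^i$. The cokernel has degree less than $i$, and the kernel has degree at most $i$. By minimality this map is onto on $H_j\mathcal B$. Hence $H_j\mathcal B(\otimes^i)\neq0$.

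Consider the spectral sequence
$$E^2_{p,s}=H_p\mathcal B\big(H_s(Z^{\otimes i})\big)\Longrightarrow H_{p+s}\mathcal B(Z^{\otimes i}).$$
By minimality it vanishes in total degrees below $j+i$. So the non-zero group $E^2_{j,i}$, which lies in the bottom row, survives. This contradicts $j+i<t$. ∎

### 4.2. Proof of Theorem 4.1

We pass from $M_n$ to its open locus by allowing poles of increasing order along $\det\varphi=0$. This is related to the filtration by highest weights that Bendel, Nakano and Pillen use to compare finite and algebraic groups [BNP11]. For the induction to close up, we treat a larger family of modules.

Let $X_{t,m}$ be the stack of Frobenius modules with a flag of subbundles $V_0\subset\dots\subset V_m=V$ such that
$$\operatorname{rk}V_j=t+j,\qquad\varphi(V_0^{(1)})\subset V_0,\qquad\varphi(V_j^{(1)})\subset V_{j-1}\quad(j\geq1).$$
Put $L_0=\det V_0^*$ and $Q_j=V_j/V_{j-1}$. For $a\in\mathbb Z^m$ put $\chi_a=\bigotimes_jQ_j^{-a_j}$. For $b\in\mathbb Z$ define
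$$N_{m,a,b}(t)=R\Gamma(X_{t,m};L_0^b\otimes\chi_a)^\vee.$$

The stack $X_{t,m}$ is the quotient of a vector space by a parabolic subgroup. Take the cocharacter with weight 1 on $V_0$ and $j+1$ on $Q_j$. It has positive weights on the coordinates of both the vector space and the unipotent radical. So these complexes have finite-dimensional homology.

Adding a Frobenius module with invertible $\varphi$ to every $V_j$ makes $N_{m,a,b}$ a $\mathrm{CGL}$-module, graded by $t$. For $m=0$ and $b=1$ it is $\mathrm{CM}$. So Theorem 4.1 is a special case of the next statement.

**Proposition 4.3.** *For all $m,a,b$, we have $\pi_{n,d}(k\otimes_{\mathrm{CGL}}N_{m,a,b})=0$ for $d<n$.*

*Proof.* **Step 1: raising $b$.** Let $t\geq1$, and let $\pi:X_{t-1,m+1}\to X_{t,m}$ forget the smallest subbundle. Its source lies in the bundle of hyperplanes $V'\subset V_0$, as the zero locus of the regular section $V_0^{(1)}\to V_0/V'$. The Koszul terms $\Lambda^jV_0^{(1)}\otimes(V_0/V')^{-j}$ have no derived pushforward for $0<j<t$. So the derived pushforward of the structure sheaf is the cone of a map from $L_0^{-1}$ to the structure sheaf.

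This map is a polynomial of degree $t$ in the entries of $\varphi|_{V_0}$, and it is invertible away from the image of $\pi$. It is therefore $\det(\varphi|_{V_0})$. Multiplication by this section and pullback along $\pi$ both commute with adding an invertible summand. We obtain cofibre sequences of $\mathrm{CGL}$-modules
$$\Sigma^{1,0}N_{m+1,(b+1,a),b+1}\longrightarrow N_{m,a,b+1}\longrightarrow N_{m,a,b}.$$
In rank $t=0$ the first term vanishes and the second map is the identity.

**Step 2: the open locus.** The colimit over $b$ of the complexes $R\Gamma(X_{t,m};L_0^b\otimes\chi_a)$ is the cohomology of $\chi_a$ on the locus where $\varphi|_{V_0}$ is invertible. Let $N_{m,a,\infty}$ be the dual module. We claim that it has no cells with $d<n$.

By Lang's theorem, on this locus $V_0$ comes from an $\mathbb F_2$-vector space $W$. Put $Q=V/V_0$, and let $B_m\subset\mathrm{GL}(Q)$ be the stabiliser of the flag. After a choice of splitting, $\varphi$ is given by a map $f:Q^{(1)}\to W$ and a strictly triangular map $\nu:Q^{(1)}\to Q$. Changing the splitting by $u\in\mathrm{Hom}(Q,W)$ replaces $f$ by $f+u^{(1)}+u\nu$. Hence the dual of $N_{m,a,\infty}(t)$ is $R\Gamma(\mathrm{GL}_t(\mathbb F_2);D(k^t))$, where
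$$D(W)=R\Gamma\big(B_m\ltimes\mathrm{Hom}(Q,W);\ \chi_a\otimes k[f,\nu]\big).$$
Here $k[f,\nu]$ is the polynomial ring on the entries of $f$ and $\nu$. The Hochschild complex makes $D$ a complex of contravariant functors of $W$, and this functoriality induces the module structure.

Filter by powers of the ideal generated by the entries of $\nu$. The weights of the torus of $B_m$ show that only finitely many steps contribute. On the quotients, $u$ acts by $f\mapsto f+u^{(1)}$. With this action $k[f]$ is induced from the trivial representation of the Frobenius kernel of $\mathrm{Hom}(Q,W)$. In characteristic 2, the cohomology of that kernel is naturally $S^j(Q\otimes W^*)$ in degree $j$ [Jan03, I.4.27].

Taking $B_m$-cohomology can only raise the cohomological degree, and it preserves bounds on the polynomial degree in $W$. So the functor $H^iD$ has degree at most $i$. The Postnikov filtration of $D$ now builds $N_{m,a,\infty}$ from modules $\Sigma^{0,i}\mathrm{CGL}_\Phi$ with $\Phi$ of degree at most $i$. The claim follows from Lemma 4.2.

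**Step 3: induction on $n$.** We treat all $m,a,b$ at once. The case $n=0$ is clear. Let $d<n$ and put
$$G_b=\pi_{n,d}(k\otimes_{\mathrm{CGL}}N_{m,a,b})^\vee.$$
By induction, the first module in the sequence of Step 1 has no cell in bidegree $(n,d-1)$. So $G_b\to G_{b+1}$ is injective.

In rank $n$, the dual of the bar construction is a finite totalisation of tensor products of cochain complexes. It therefore commutes with the colimit over $b$. Thus $G_b$ injects into $G_\infty$, which is zero by Step 2. ∎

**Remark 4.4.** Dually, we have an embedding $A\subset\Delta_{\mathrm{CGL}}^\vee$. By [Wan26, §6.1] the target is one-dimensional in gradings 1 and 2, so this embedding extends Wang's embedding of $A(1)$. For the same reason, its twist by the inverse-transpose automorphism agrees with it on $A(1)$. We get a map $A*_{A(1)}A\to\Delta^\vee_{\mathrm{CGL}}$ from the amalgamated free product. Both sides have dimensions $1,1,1,2,3,3$ in gradings 0 to 5. We leave open whether this map is an isomorphism.

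## 5. Applications to higher-order stability

Theorem 1.3 follows from Theorem 1.1 and the next proposition. The argument adapts the classical use of the elements $P^s_t$ to study vanishing lines over the Steenrod algebra [AD73], [Pal01].

**Proposition 5.1.** *Let $R$ be a connected $\mathbb E_\infty$-algebra satisfying (SCE), with a surjection of Hopf algebras $\Delta_R\to A_*$. Then the conclusion of Theorem 1.3 holds for $R$.*

*Proof.* The quotient Hopf algebra $k[\xi_t]/(\xi_t^{2^t})$ of $A_*$ is dual to the exterior algebra on $P^0_t,\dots,P^{t-1}_t$. Let $E$ be the exterior subalgebra on $P^s_t$, which has degree $N$. The surjection of coalgebras $\Delta_R\to E^\vee$ gives $\mathbb E_1$-maps
$$R\to\mathrm{Cobar}(\Delta_R)\to\mathsf K:=\mathrm{Cobar}(E^\vee),\qquad\pi_{*,*}\mathsf K=k[h],\quad|h|=(N,N-1).$$
For a finite $R$-module $Y$ put $\kappa(Y)=h^{-1}\pi_{*,*}(\mathsf K\otimes_RY)$. This is a homology theory with values in finite-dimensional graded $k[h^{\pm1}]$-vector spaces, and $\kappa(R)\ne0$.

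Suppose $Y$ has a vanishing line of slope $\lambda>1-\frac1N$. We may assume $\lambda\le1$. Base change to $\mathrm{Cobar}(\Delta_R)$ preserves such vanishing lines ([RW25, Theorem 7.1], recalled in [Wan26, §5]). By the Milnor–Moore theorem $\Delta_R$ is cofree over $k[\xi_t]/(\xi_t^{2^t})$, and hence over $E^\vee$. So the cells of $\mathsf K$ as a $\mathrm{Cobar}(\Delta_R)$-module are $k\,\square_{E^\vee}\Delta_R$, and they lie on the line $d=n$. It follows that $\mathsf K\otimes_RY$ has a vanishing line of slope $\lambda$. Every class in it is then $h$-power torsion, so $\kappa(Y)=0$.

Apply this to $Y=R/(\alpha_1,\dots,\alpha_r)$. There is a least $i$ with $\kappa(R/(\alpha_1,\dots,\alpha_i))=0$. Then $\alpha_i$ acts invertibly on the non-zero space $\kappa(R/(\alpha_1,\dots,\alpha_{i-1}))$, so it is non-nilpotent. The quantity $Nd-(N-1)n$ takes only finitely many values on that space, so $\alpha_i$ must preserve it. That is, $\alpha_i$ has slope $1-\frac1N$.

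A vanishing line of slope 1 would require such an $\alpha_i$ for infinitely many $N$, which is impossible. ∎

## 6. From $\mathbb F_2$ to $\mathrm{GL}_n(\mathcal O)$

For general $\mathcal O$, define $\Psi$ by first reducing to $\mathbb F_2$. The map $\Delta_{\mathrm{CGL}(\mathbb Z)}\to\Delta_{\mathrm{CGL}(\mathbb F_2)}$ factors through $\Delta_{\mathrm{CGL}(\mathcal O)}$. To finish the proof of Theorem 1.1, it suffices to show that this map is onto.

For $\mathcal O=\mathbb Z$ or $\mathbb F_2$, the group $\Delta_{\mathrm{CGL}(\mathcal O)}(n)$ is the group of $\mathrm{GL}_n(\mathcal O)$-coinvariants of $\widetilde H_{n-2}(\mathcal S(\mathcal O^n);k)$ [RW25, §1.6]. So the following is enough.

**Proposition 6.1.** *For each of the four posets in Theorem 2.1, reduction from $\mathbb Z$ to $\mathbb F_2$ is surjective on top reduced homology.*

*Proof.* For $\mathcal T(V)$, the top homology is spanned by apartments, and bases lift.

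For $\mathcal T(V,W)$, we use Quillen's join decomposition (compare [GKRW18b, §3]). Choose a basis of $V$ whose first $w$ vectors span $W$. For $i>w$, let $D_i$ be the set of vectors with entries in $\{0,1\}$ whose last non-zero entry is the $i$-th. Taking spans maps the poset of faces of the join $D_{w+1}*\dots*D_n$ to $\mathcal T(V,W)$. It does so over both rings, compatibly with reduction. It is enough to show that over $\mathbb F_2$ this map is a homotopy equivalence.

This is clear for $n\le w+1$. For larger $n$, let $V'$ be the span of the first $n-1$ basis vectors. Remove from $\mathcal T(V,W)$ the lines not contained in $V'$, which are the lines spanned by elements of $D_n$. The remaining poset deformation retracts to $\mathcal T(V',W)$ by $U\mapsto U\cap V'$. The same map identifies the link of each removed line with $\mathcal T(V',W)$. The face poset of the join has the same description, using deletion of the vertex in $D_n$, and taking spans respects the two descriptions. The assertion follows by induction on $n$.

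For the split posets we use Quillen's fibre theorem [Qui78, Theorem 9.1]. Let $f:\mathcal X\to\mathcal Y$ be a map to a spherical poset whose fibres $f_{\le y}$ and links $\mathcal Y_{>y}$ are spherical of complementary dimensions. The theorem filters the top homology of $\mathcal X$. The quotients are the top homology of $\mathcal Y$, and sums of the groups
$$\widetilde H_{\rm top}(\mathcal Y_{>y})\otimes\widetilde H_{\rm top}(f_{\le y}).$$
This filtration is natural for maps preserving heights in $\mathcal Y$. In both cases below, reduction preserves heights and is onto on elements of $\mathcal Y$. So we need only check surjectivity for $\mathcal Y$, the links and the fibres.

First take $f:\mathcal S(V,W)\to\mathcal T(V,W)$, sending $(V_0,V_1)$ to $V_0$. The link of $U$ is $\mathcal T(V/U,W)$. If $U\oplus W=V$, the fibre has a greatest element and is contractible. Otherwise, passing to $V/W$ and taking annihilators identifies the fibre with $\mathcal S((V/W)^*,U^\circ)$, where $U^\circ$ is the annihilator of $U$. As $V/W$ has smaller rank, the case of $\mathcal S(V,W)$ follows by induction.

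Finally take $f:\mathcal S(V)\to\mathcal T(V)$, given by the same formula. The link of $U$ is $\mathcal T(V/U)$ and the fibre is $\mathcal S(V^*,U^\circ)$. Both have been treated. ∎
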